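\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,times}
\usepackage[UKenglish]{babel}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\let\eps=\varepsilon
\let\phi=\varphi
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calT}{\mathcal{T}}

\title{The Transience of all Acknowledgement-Based Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

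\begin{abstract}
We prove MacPhee's conjecture that no acknowledgement-based contention-resolution protocol is stable for any positive arrival rate. Messages arrive at a shared channel in a Poisson stream of rate~$\lambda$, and a message leaves when it is the only one to send in some time step. In an acknowledgement-based protocol a message may choose its sending times, measured from its arrival, by any randomised rule, but it learns only whether its own attempts succeed. Instability of every such protocol was known for $\lambda>0.531$. Goldberg and Lapinskas recently proved Aldous's conjecture, showing that protocols in the subclass of backoff protocols are not positive recurrent for any $\lambda>0$. We strengthen their theorem in two ways. First, every acknowledgement-based protocol is transient for every $\lambda>0$. Almost surely, the backlog at time~$t$ is $\omega(\log t)$, and along a subsequence it is $t^{1-o(1)}$. Second, every backoff protocol has throughput zero. Almost surely, its backlog is $(\lambda-o(1))t$, which is asymptotically as large as possible.
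\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{multiple-access channel} can deliver one message in each time step. If two or more messages send in the same step then they collide, and all of them must try again. A contention-resolution protocol tells each message when to send. The protocol is \emph{acknowledgement-based} if a message has no information apart from its own age and the outcomes of its own attempts. As long as a message is in the system, all of these outcomes have been failures, so it may as well choose all of its sending times at birth. This leads to the following model, due to Kelly~\cite{Kelly}. As is customary, we refer to messages as \emph{balls}.

\begin{definition}\label{def:process}
An \emph{acknowledgement-based protocol} is a probability distribution~$\mu$ on subsets of~$\Z_{\ge0}$. The \emph{process} with protocol~$\mu$ and birth rate $\lambda>0$ starts empty. The numbers of balls born at steps $1,2,\dots$ are independent Poisson variables with mean~$\lambda$, and each ball independently draws a \emph{schedule} $S\sim\mu$. A ball born at step~$b$ has \emph{age} $t-b$ at step~$t$, and is \emph{scheduled} at the steps in $b+S$. It \emph{sends} at each of these steps until it is the only sender, at which point it \emph{escapes}. The \emph{backlog} $N(t)$ is the number of balls that have been born, but have not escaped, by the end of step~$t$.
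\end{definition}

The process is \emph{stable} if its expected return time to the empty state is finite. It is \emph{transient} if, almost surely, it is empty only finitely often.

The best-known examples are \emph{backoff protocols}. These are specified by a \emph{send sequence} $p_0,p_1,\ldots\in(0,1]$, and a ball that has failed $k$~times sends in the next step with probability~$p_k$. Aldous~\cite{Aldous} proved that binary exponential backoff, where $p_k=2^{-k}$, is unstable for every $\lambda>0$. In fact he proved that its throughput is zero, meaning that only $o(t)$ balls escape in $t$~steps. He conjectured that all backoff protocols are unstable, and Goldberg and Lapinskas~\cite{GL} proved this in 2026. Their theorem leaves open whether a backoff process can be null recurrent, and they ask whether it is always transient. They also highlight the following more general problem, which was raised as a question by Kelly~\cite{Kelly} and as a conjecture by MacPhee~\cite{MacPhee}.

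\begin{conjecture}[MacPhee's Conjecture]\label{conj:macphee}
No acknowledgement-based protocol is stable for any birth rate $\lambda>0$.
\end{conjecture}

Our first theorem proves the conjecture and answers the question about transience.

\begin{theorem}\label{thm:main}
Consider any acknowledgement-based protocol and any birth rate $\lambda>0$. Almost surely,
\[
\lim_{t\to\infty}\frac{N(t)}{\log t}=\infty
\qquad\text{and}\qquad
\limsup_{t\to\infty}\frac{\log N(t)}{\log t}=1.
\]
In particular, the process is transient.
\end{theorem}

No assumption is made about the waiting times between sends, which may have any joint distribution. Our second theorem determines the asymptotic growth of the backlog for backoff protocols. It extends the full conclusion of Aldous's theorem to every send sequence.

\begin{theorem}\label{thm:backoff}
Consider any backoff protocol and any birth rate $\lambda>0$. Almost surely, only $o(t)$ balls escape during the first $t$ steps, and so $N(t)/t\to\lambda$.
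\end{theorem}

Neither proof uses the theorem of~\cite{GL}.

\subsection{Proof sketch}

Both proofs start from the fact that jamming the channel is cheap. Among the balls born in an interval of length~$L$, the expected number scheduled at a typical step of the interval tends to infinity with~$L$. So with probability $e^{-o(L)}$ these balls cause a collision at every step of the interval.

\paragraph{Backoff protocols.}
Suppose that an external source jams each step independently with probability~$g$. If $g$ is close to~$1$ then the throughput is small. We show that, as long as few steps permit an escape, a fixed amount of this external noise can be withdrawn.

Choose a large $W$ such that, without escapes, a constant fraction of the balls of age less than~$W$ would send with probability at least~$1/W$. If there have been few recent escapes then these balls replace the withdrawn noise, so there continue to be few escapes. This state of affairs lasts for $e^{\Omega(W)}$ steps. It is started by any jam of length~$2W$, and such a jam occurs within $e^{o(W)}$ steps. Repeating the argument takes $g$ down to~$0$.

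\paragraph{General protocols.}
A general protocol may have rigid waiting times, and then its noise need not resemble independent jamming. We measure an initial segment~$A$ of a schedule by the size $d=|A-A|$ of its difference set, and prove two estimates.

The first says that a typical ball fails at all of its attempts in~$A$ with probability $e^{-o(d)}$. If $|A|=o(d)$ then we can afford to block the attempts one at a time. Otherwise $A$ has small doubling, and we show that it can be covered efficiently by long intervals, each of which is cheap to jam.

The second says that, once balls have made these attempts, a jam can be kept going by intervening at only an $e^{-\Omega(d)}$ fraction of the steps. A cluster of $n$ escapes occupies $n$ steps at which only $n$ balls are scheduled in total. By Ruzsa's triangle inequality, the expected number of balls scheduled at any $n$ given steps is $\Omega(\sqrt{nd})$. A container argument turns this into a bound for all possible clusters at once. We intervene only when a cluster is about to reach a size that is a small multiple of~$d$.

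Now let $\ell_d$ be the typical age at which the difference set reaches size~$d$. The first estimate gives a backlog of about $\ell_de^{-o(d)}$. By the second, about $\ell_de^{-\Omega(d)}$ interventions carry a jam through this scale. So either the first estimate already gives a large backlog, or so few interventions are needed that newborn balls eventually supply them by chance. In the latter case the throughput is zero.

\subsection{Context}

Kelly and MacPhee~\cite{KM} determined when a protocol delivers only finitely many balls. Their criterion is in terms of the number of balls that would send at each step if nothing escaped, and Lemma~\ref{lem:full} uses the same quantity. For the class of all acknowledgement-based protocols, Kelly~\cite{Kelly} proved instability for $\lambda>0.567$. Goldberg, Jerrum, Kannan and Paterson~\cite{GJKP} lowered this to $0.531$, and proved that backoff protocols are transient for $\lambda\ge0.42$. For arbitrary $\lambda>0$, Goldberg and Lapinskas first treated all backoff protocols outside a special family~\cite{GLold}, and then all backoff protocols~\cite{GL}.

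Several of our ingredients come from these papers. Bounding the population below by subtracting the escapes from an escape-free population goes back to Aldous~\cite{Aldous}. Monotone couplings and the splitting of births into independent streams are used throughout~\cite{GLold,GL}. Our alternative between long-lived balls and a persistent jam follows the outline of~\cite{GL}, and Lemma~\ref{lem:survive} plays the role of the bottleneck argument there. The new ingredients are the withdrawal of external noise, the use of difference sets, and the guarded process of Section~\ref{sec:guard}.

We also borrow ideas from other areas. Using expansion to control an iterative process on a sparse incidence structure is familiar from expander codes~\cite{SS}. The encoding in Lemma~\ref{lem:thin} is an instance of the fingerprint-and-container method of Kleitman and Winston~\cite{KW}. Lemma~\ref{lem:cover} uses Ruzsa's covering argument (see~\cite{TV}) to prove a version of the known fact that infinite approximate subgroups of~$\Z$ have bounded gaps; see Fish~\cite{Fish} for this and for the earlier work of Schreiber.

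\subsection{Related work}

Stability becomes possible when the model is changed. H\aa stad, Leighton and Rogoff~\cite{HLR} showed that superlinear polynomial backoff is stable when messages wait in a fixed number of queues. Goldberg, MacKenzie, Paterson and Srinivasan~\cite{GMPS} obtained constant expected delay for small Poisson arrival rates when messages share a global clock. Thus the absence of such a clock is essential in Theorem~\ref{thm:main}. Cai et al.~\cite{CCDKPP} study the effect of a global clock on latency when finitely many messages arrive adversarially.

\subsection{Organisation of the paper}

Sections~\ref{sec:prelim}--\ref{sec:jammed} contain standard inequalities, a reduction, and the basic facts about jamming. Section~\ref{sec:backoff} proves Theorem~\ref{thm:backoff} and is not needed afterwards. Section~\ref{sec:diff} introduces difference sets. Sections~\ref{sec:survive} and~\ref{sec:guard} prove the two estimates from the sketch, and Section~\ref{sec:final} combines them to prove Theorem~\ref{thm:main}. Section~\ref{sec:discussion} describes what remains open.

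\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. Intervals of steps or ages, such as $[a,b]$ and $(a,b]$, contain only integers. For $A,B\subseteq\Z$ we write $A\pm B=\{a\pm b: a\in A,\ b\in B\}$, and $iA$ denotes the sum of $i$ copies of~$A$. Inside probabilities and expectations, $S$ denotes a schedule drawn from~$\mu$. Constants may depend on $\mu$ and~$\lambda$.

If $Y$ is Poisson with mean~$\nu$ and $u\ge0$, then direct calculation and Markov's inequality give
\begin{equation}\label{eq:poisson}
\E[2^{-Y}]=e^{-\nu/2},\qquad
\E[Y2^{-Y}]\le\nu e^{-\nu/2},\qquad
\pr(Y\le u)\le2^ue^{-\nu/2}.
\end{equation}
We use the following well-known results.

\begin{lemma}[Harris's inequality; see~\cite{BLM}]\label{lem:harris}
If $\calE_1,\dots,\calE_k$ are increasing events determined by finitely many independent real random variables, then $\pr(\bigcap_i\calE_i)\ge\prod_i\pr(\calE_i)$.
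\end{lemma}

\begin{lemma}[Bounded differences; see~\cite{BLM}]\label{lem:bd}
Let $Z$ be a function of $k$ independent random variables, and suppose that changing any one of them changes $Z$ by at most~$c$. For $x>0$, each of $\pr(Z\ge\E Z+x)$ and $\pr(Z\le\E Z-x)$ is at most $\exp(-2x^2/(kc^2))$.
\end{lemma}

\begin{lemma}[See~{\cite[Chapters 2 and 6]{TV}}]\label{lem:ruzsa}
Let $A$ and $B$ be finite non-empty sets of integers.
\begin{enumerate}[(i)]
\item (Ruzsa's triangle inequality.) $|B|\,|A-A|\le|B-A|^2$.
\item (The Pl\"unnecke--Ruzsa inequality.) If $|A-A|\le C|A|$, then $|iA-jA|\le C^{i+j}|A|$ for all positive integers $i$ and~$j$.
\end{enumerate}
\end{lemma}

\section{Reducing to standard protocols}\label{sec:reduction}

\begin{definition}
A protocol is \emph{standard} if $\pr(0\in S)>0$ and $S$ is almost surely infinite.
\end{definition}

Every backoff protocol is standard.

\begin{observation}\label{obs:standard}
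It suffices to prove Theorem~\ref{thm:main} for standard protocols.
\end{observation}
\begin{proof}
Suppose that $S$ is finite with positive probability. Then some particular finite schedule has positive probability. Two balls that are born at the same step with this schedule always send together, so neither escapes. By the strong law of large numbers, $N(t)=\Theta(t)$ almost surely.

Otherwise, let $a$ be the least integer with $\pr(a\in S)>0$. The protocol with schedules $S-a$ is standard; let $N'$ be its backlog, using the same balls. The original process has the same sends and escapes, delayed by $a$ steps, so $N(t+a)\ge N'(t)$. Since also $N(t)=O(t)$ almost surely, both conclusions pass from $N'$ to~$N$.
\end{proof}

\section{Jammed processes}\label{sec:jammed}

We extend Definition~\ref{def:process} by allowing a set of steps to be \emph{jammed}. Balls send as usual at a jammed step, but none escapes. A step is \emph{blocked} if it is jammed or has at least two senders, and otherwise it is \emph{open}. Thus a ball escapes at the first open step at which it is scheduled. The following comparison is deterministic, so it applies however the jammed steps are chosen.

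\begin{lemma}\label{lem:compare}
Let $X$ be a process, possibly with jammed steps. Let $Y$ be a process on a subset of the balls of~$X$, in which each ball uses an initial segment of its schedule (possibly all of it). Suppose that every step in $[1,T]$ that is jammed in~$Y$ is blocked in~$X$. Then every step in $[1,T]$ that is blocked in~$Y$ is blocked in~$X$.
\end{lemma}
\begin{proof}
We use induction on the step~$t$. The case where $t$ is jammed in~$Y$ is covered by the hypothesis, so it suffices to show that a ball which sends at~$t$ in~$Y$ also sends at~$t$ in~$X$. The ball is scheduled at the same earlier steps in both processes. All of these were blocked in~$Y$, and so by induction they were blocked in~$X$. Hence the ball is still in~$X$ at step~$t$, and it sends.
\end{proof}

\begin{definition}
For $g\in[0,1]$, the \emph{$g$-noisy process} is the process of Definition~\ref{def:process} with each step jammed with probability~$g$, independently of the other steps and of the balls. Let $q_t(g)$ be the probability that step~$t$ is open in this process.
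\end{definition}

Deleting the balls born at step~$1$ leaves a copy of the $g$-noisy process that starts one step later. So Lemma~\ref{lem:compare} gives $q_{t+1}(g)\le q_t(g)$, and we may define $q(g)=\lim_{t\to\infty}q_t(g)$.

\begin{lemma}\label{lem:zero}
If $q(0)=0$ then, almost surely, only $o(t)$ balls escape during the first $t$ steps of the original process, and $N(t)/t\to\lambda$.
\end{lemma}
\begin{proof}
Fix $\eps>0$ and choose $L$ with $\sum_{t\le L}q_t(0)\le\eps L$. In each interval $(iL,(i+1)L]$, run the process on just the balls born in that interval. The resulting numbers of open steps are independent and identically distributed, with mean at most $\eps L$. By Lemma~\ref{lem:compare}, they bound the numbers of escapes in the original process. The strong law of large numbers shows that, almost surely, there are at most $(\eps+o(1))t$ escapes and $(\lambda+o(1))t$ births by step~$t$. Now let $\eps\to0$.
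\end{proof}

\begin{definition}
An interval~$I$ of steps is \emph{full} if, at every step of~$I$, at least two balls born in~$I$ are scheduled. Let $e^{-\phi_\lambda(L)}$ be the probability that a given interval of length~$L$ is full when the birth rate is~$\lambda$.
\end{definition}

\begin{lemma}\label{lem:full}
Every step of a full interval is blocked. For a standard protocol and any $\lambda>0$, the quantity $\phi_\lambda(L)$ is finite for all~$L$, and $\phi_\lambda(L)=o(L)$.
\end{lemma}
\begin{proof}
If a full interval had a first open step, then no ball born in the interval would have escaped before that step. The step would then have two senders, a contradiction.

Let $H(a)=\E|S\cap[0,a]|$. The number of balls born in~$I$ and scheduled at the $(a+1)$'st step of~$I$ is Poisson with mean $\lambda H(a)$. Classify the balls born in~$I$ by the set of steps of~$I$ at which they are scheduled. The class sizes are independent, so Lemma~\ref{lem:harris} gives
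\[
\phi_\lambda(L)\le\sum_{a=0}^{L-1}-\log\Big(1-\big(1+\lambda H(a)\big)e^{-\lambda H(a)}\Big).
\]
Since $H(0)>0$ and $H(a)\to\infty$, the terms are finite and tend to~$0$.
\end{proof}

\section{Backoff protocols have zero throughput}\label{sec:backoff}

We first isolate the property of backoff protocols that we need. For a schedule~$S$, let $h_a(S)$ be the conditional probability that $a\in S$, given $S\cap[0,a)$. We call this the \emph{send probability} at age~$a$ of a ball with schedule~$S$. It is defined whether or not the ball has escaped.

\begin{definition}
A standard protocol is \emph{diffuse} if there is a $\gamma>0$ such that, for infinitely many positive integers~$W$,
\begin{equation}\label{eq:diffuse}
\sum_{a=0}^{W-1}\pr\big(h_a(S)\ge1/W\big)\ge\gamma W.
\end{equation}
\end{definition}

\begin{observation}\label{obs:diffuse}
Every backoff protocol is diffuse, with $\gamma=1/4$.
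\end{observation}
\begin{proof}
Here $h_a(S)=p_{|S\cap[0,a)|}$. If $\inf_kp_k>0$ then every large~$W$ works. Otherwise, there are indices~$j$ for which $p_j=\min_{k\le j}p_k$ and $p_j$ is arbitrarily small. Take such a~$j$ with $p_j\le1/2$, and let $W=\lceil1/p_j\rceil$. The waiting time for the $(j+1)$'st attempt is geometric with parameter~$p_j$. If it exceeds~$a$, then $|S\cap[0,a)|\le j$ and so $h_a(S)\ge1/W$. For $a<W$ this has probability $(1-p_j)^a\ge(1-p_j)^{1/p_j}\ge1/4$.
\end{proof}

Lemma~\ref{lem:withdraw} withdraws some of the external noise. It is important that $\delta$ does not depend on~$g$.

\begin{lemma}\label{lem:withdraw}
Fix a diffuse protocol and a birth rate $\lambda>0$. Let $\eps_0=\gamma\lambda/8$ and $\delta=(1-e^{-\eps_0/3})^2$. Suppose that $g,g'\in[0,1]$ satisfy $1-g'=(1-\delta)(1-g)$ and $q(g')<\eps_0$. Then $q(g)\le q(g')$.
\end{lemma}
\begin{proof}
Fix $\eps$ with $q(g')<\eps<\eps_0$, and then fix $L$ with
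\begin{equation}\label{eq:L}
\sum_{t=1}^Lq_t(g')<\eps L.
\end{equation}
We let $W$ tend to infinity through integers satisfying~\eqref{eq:diffuse}, keeping $\eps$ and~$L$ fixed. Let $X$ be the $g$-noisy process. A ball is \emph{useful} at step~$t$ if its age is in $[L,W)$ and its send probability is at least~$1/W$. Step~$t$ is \emph{supported} if at least $\eps_0W$ of these balls have not escaped from~$X$ before step~$t$.

\medskip\noindent\textbf{Extracting independent noise:}
Let $U_1,U_2,\dots$ be uniform on the real interval $[0,1]$, independent of each other and of~$X$. Let $\calF_t$ be generated by $U_1,\dots,U_t$, the jamming and births up to step~$t$, and the steps up to~$t$ at which each ball is scheduled. Then $\calF_{t-1}$ determines which balls are useful at step~$t$, and whether $t$ is supported. Conditioned on $\calF_{t-1}$, the balls born before~$t$ are scheduled at~$t$ independently, each with its send probability.

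Let $\pi_t$ be the probability, conditioned on $\calF_{t-1}$, that at least two useful balls send in~$X$ at step~$t$. If $t$ is supported, then the remaining useful balls contain two disjoint groups of size at least $\eps_0W/3$, so $\pi_t\ge\delta$. Define $\xi_t\in\{0,1\}$ as follows.
\begin{itemize}
\item If $t$ is supported, then $\xi_t=1$ exactly when at least two useful balls send and $U_t\le\delta/\pi_t$.
\item Otherwise, $\xi_t=1$ exactly when $U_t\le\delta$.
\end{itemize}
Let $Z_t$ record whether $t$ is jammed in~$X$, the number of births at~$t$, and which balls of age less than~$L$ are scheduled at~$t$. Conditioned on $\calF_{t-1}$, the variable $\xi_t$ is Bernoulli with parameter~$\delta$ and is independent of~$Z_t$. Also, the conditional law of~$Z_t$ depends only on $Z_1,\dots,Z_{t-1}$. By induction, $\xi_1,\xi_2,\dots$ are independent of each other and of the whole sequence $Z_1,Z_2,\dots$.

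For $i\ge0$, let $Y_i$ be the process during $I_i=(iL,(i+1)L]$ which uses only the balls born in~$I_i$, and in which $t\in I_i$ is jammed if it is jammed in~$X$ or $\xi_t=1$. By the previous paragraph, $Y_0,Y_1,\dots$ are independent copies of the first $L$ steps of the $g'$-noisy process. Call $t\in I_i$ \emph{risky} if it is open in~$Y_i$. A supported step with $\xi_t=1$ is blocked in~$X$. So Lemma~\ref{lem:compare} gives the following.
\begin{equation}\label{eq:risky}
\text{If $t\in I_i$ is open in $X$ and all steps in $(iL,t]$ are supported, then $t$ is risky.}
\end{equation}

\noindent\textbf{Three likely events:}
For $t\ge W$, the number of balls that are useful at step~$t$, including those that have escaped, is Poisson with mean at least $\lambda(\gamma W-L)\ge4\eps_0W$. By~\eqref{eq:poisson}, it is less than $2\eps_0W$ with probability at most $(2/e)^{2\eps_0W}$. An interval of length~$W$ meets at most $W/L+2$ of the intervals~$I_i$. So by~\eqref{eq:L} and Lemma~\ref{lem:bd}, it contains more than $\eps W$ risky steps with probability $e^{-\Omega(W)}$. Choose $c>0$, independent of~$W$, so that both probabilities are at most $e^{-2cW}$ for large~$W$. Let $T=\lfloor e^{cW}\rfloor$, and define the following events.
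\begin{itemize}
\item $\calE_1$: at every step in $[W,T]$, at least $2\eps_0W$ balls are useful.
\item $\calE_2$: every interval of length~$W$ in $[1,T]$ contains at most $\eps W$ risky steps.
\item $\calE_3$: some interval of length~$2W$ in $[1,T/2]$ is full.
\end{itemize}
By a union bound, $\calE_1$ and $\calE_2$ have probability $1-o(1)$. So does~$\calE_3$, because $[1,T/2]$ contains $\lfloor T/(4W)\rfloor$ disjoint intervals of length~$2W$, and by Lemma~\ref{lem:full} these are independently full with probability $e^{-o(W)}$.

\medskip\noindent\textbf{The jam persists:}
Suppose that all three events occur. By~$\calE_3$, there is a multiple $t_1$ of~$L$ with $W\le t_1\le T/2$ such that every step in $(t_1-W,t_1]$ is blocked in~$X$. We prove by induction that every $t\in(t_1,T]$ is supported. By the inductive hypothesis and~\eqref{eq:risky}, every open step of~$X$ in $(t-W,t)$ is risky. By~$\calE_2$, at most $\eps W$ balls escape during this interval. The balls that are useful at~$t$ were born after $t-W$, so by~$\calE_1$ at least $2\eps_0W-\eps W\ge\eps_0W$ of them remain. This completes the induction.

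Applying~\eqref{eq:risky} and~$\calE_2$ once more, at most $\eps W$ steps in $(T-W,T]$ are open in~$X$. Hence
\[
q(g)\le\frac1W\sum_{t=T-W+1}^Tq_t(g)\le\eps+o(1).
\]
Let $W\to\infty$, and then let $\eps$ decrease to $q(g')$.
\end{proof}

By Observation~\ref{obs:diffuse}, the following theorem contains Theorem~\ref{thm:backoff}.

\begin{theorem}\label{thm:diffuse}
Consider any diffuse protocol and any birth rate $\lambda>0$. Almost surely, only $o(t)$ balls escape during the first $t$ steps, and $N(t)/t\to\lambda$.
\end{theorem}
\begin{proof}
Let $g_k=1-(1-\delta)^k$. Jammed steps are not open, so $q(g_k)\le(1-\delta)^k$. For large~$k$ this is less than~$\eps_0$, and then $k$ applications of Lemma~\ref{lem:withdraw} give
\[
q(0)=q(g_0)\le q(g_1)\le\dots\le q(g_k)\le(1-\delta)^k.
\]
Thus $q(0)=0$, and Lemma~\ref{lem:zero} applies.
\end{proof}

\section{Difference sets of schedules}\label{sec:diff}

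For the rest of the proof of Theorem~\ref{thm:main}, fix a standard protocol and a birth rate $\lambda>0$. Colour each ball red or blue, independently and uniformly. The two colours form independent streams, each with birth rate $\rho=\lambda/2$. Write $\phi$ for~$\phi_\rho$.

\begin{definition}\label{def:Sd}
For an infinite set $S\subseteq\Z_{\ge0}$ and a positive integer~$d$, let $S_d$ be the shortest initial segment of~$S$ with $|S_d-S_d|\ge d$. Let $\ell_d$ be the least integer with $\pr(\max S_d\le\ell_d)\ge1/2$.
\end{definition}

Every finite set~$A$ satisfies $|A|\le|A-A|\le|A|^2$, and deleting one element of~$A$ removes at most $2|A|$ differences. Hence
\begin{equation}\label{eq:sizes}
\sqrt d\le|S_d|\le d\qquad\text{and}\qquad d\le|S_d-S_d|\le3d.
\end{equation}
The sets $S_d$ increase to~$S$. The sequence $\ell_d$ is non-decreasing, and $\ell_d\ge1$ for $d\ge2$. By minimality, $\pr(\max S_d\ge\ell_d)\ge1/2$.

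Suppose that time is cut into intervals of length~$L$. The intervals that meet $b+S_d$ are disjoint subsets of $b+S_d+[-L,L]$, so there are at most $|S_d+[-L,L]|/L$ of them. The following lemma shows that, for a suitable~$L$, making all of them full is cheap compared with~$d$.

\begin{lemma}\label{lem:cover}
For every infinite set $S\subseteq\Z_{\ge0}$, as $d\to\infty$,
\[
\min_{1\le L\le d}\ \frac{\phi(L)}{L}\,\big|S_d+[-L,L]\big|=o(d).
\]
\end{lemma}
\begin{proof}
Suppose for contradiction that, for some $\eps>0$, the minimum is at least $\eps d$ for all~$d$ in an infinite set~$\calD$. Taking $L=1$ gives $\eps d\le3\phi(1)|S_d|$. So by~\eqref{eq:sizes}, there is a constant~$C$ such that $|S_d-S_d|\le C|S_d|$ for all $d\in\calD$.

We first show that $S-S$ has bounded gaps. Consider a finite set $F\subseteq2S-S$ such that the translates $f+S$ with $f\in F$ are pairwise disjoint. For large $d\in\calD$ we have $F\subseteq2S_d-S_d$, so Lemma~\ref{lem:ruzsa}(ii) gives
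\[
|F|\,|S_d|\le|3S_d-S_d|\le C^4|S_d|.
\]
We can therefore choose such an~$F$ of maximum size. For every $y\in2S-S$, the set $y+S$ meets $f+S$ for some $f\in F$, which means that $y-f\in S-S$. Choose $s\in S$ with $s>\max F$, and let $G=s-\min F$. Given $x\in S-S$, take $y=x+s$. We obtain an element $x+s-f$ of $S-S$ in the interval $(x,x+G]$. Since $S-S$ is symmetric and contains~$0$, it follows that $S-S+[0,G]=\Z$.

Now fix~$L$. For large $d\in\calD$ we have $L\le d$ and $[-L,L]\subseteq S_d-S_d+[0,G]$. Hence
\[
\big|S_d+[-L,L]\big|\le(G+1)\,|2S_d-S_d|\le(G+1)C^3d.
\]
Thus $\eps\le(G+1)C^3\phi(L)/L$ for every~$L$, contradicting Lemma~\ref{lem:full}.
\end{proof}

\section{Long-lived balls}\label{sec:survive}

We now use blue balls to keep red balls in the system.

\begin{lemma}\label{lem:survive}
For every $\eps>0$ there is a $d_1$ such that the following holds. Let $d\ge d_1$ and $T\ge1$ be integers, and let $u=\min\{T,\ell_d\}e^{-\eps d}$. Then $\pr(N(T)\le u)\le2e^{-u}$.
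\end{lemma}
\begin{proof}
The convergence in Lemma~\ref{lem:cover} holds for almost every schedule, so it holds in probability. Thus for large~$d$, with probability at least~$1/4$, we have $\max S_d\ge\ell_d$ and the minimum in that lemma is at most $\eps d/4$. By the pigeonhole principle, there is an $L\le d$ such that the set
\[
\calG=\Big\{S:\ \max S_d\ge\ell_d\ \text{ and }\ \frac{\phi(L)}{L}\big|S_d+[-L,L]\big|\le\frac{\eps d}4\Big\}
\]
has probability at least $1/(4d)$.

Cut time into consecutive intervals of length~$L$, and \emph{mark} those that are full when only blue balls are counted. The marks are independent, and each has probability $e^{-\phi(L)}$. Let $M=\min\{T,\ell_d\}$. For $b\in(T-M,T]$, call the pair $(b,S)$ \emph{protected} if $S\in\calG$ and every step in $(b+S)\cap[1,T]$ lies in a marked interval. By Lemma~\ref{lem:full}, a ball whose birth step and schedule form a protected pair is counted by $N(T)$. Conditioned on the blue balls, the number of such red balls is Poisson with mean $\rho Z$, where
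\[
Z=\sum_{b=T-M+1}^T\mu\big(\{S:(b,S)\text{ is protected}\}\big).
\]

For $S\in\calG$ and $b$ in this range, $T-b<\max S_d$, so $(b+S)\cap[1,T]\subseteq b+S_d$. Hence $(b,S)$ is protected with probability at least $e^{-\eps d/4}$, and
\[
\E Z\ge y:=\frac{Me^{-\eps d/4}}{4d}.
\]
The variable $Z$ depends on at most $M$ marks. For each~$S$, at most $L|S_d|\le d^2$ translates of~$S_d$ meet a given interval, so changing one mark changes $Z$ by at most~$d^2$. By Lemma~\ref{lem:bd},
\[
\pr(Z\le y/2)\le\exp\Big(-\frac{y^2}{2Md^4}\Big)=\exp\Big(-\frac{Me^{-\eps d/2}}{32d^6}\Big).
\]
If $d$ is large, independently of~$T$, then this is at most~$e^{-u}$, and also $\rho y/2\ge4u$. By~\eqref{eq:poisson}, $\pr(N(T)\le u)\le e^{-u}+2^ue^{-2u}\le2e^{-u}$.
\end{proof}

\section{The guarded process}\label{sec:guard}

In this section we construct a process on the red balls that is almost always blocked, but that needs very few jammed steps. We then show that, when these steps are few enough, blue balls can do the jamming.

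\subsection{Thin sets}

We truncate the schedules at a point that increases slowly with the birth time.

\begin{definition}\label{def:trace}
Partition the positive integers into consecutive intervals called \emph{epochs}, where epoch $d\ge1$ has length $2(d+2)\ell_{d+2}$. Let $d(t)$ be the index of the epoch containing~$t$. The \emph{trace} of a red ball with schedule~$S$, born at a step~$b$ in epoch~$d$, is the set
\[
b+\big(S_{d+1}\cap[0,\ell_{d+1}]\big).
\]
Two steps are \emph{adjacent} if the trace of some red ball contains both. A set of steps is \emph{connected} if it induces a connected graph. For a set $B$ of steps, $\Gamma(B)$ is the number of red balls whose traces meet~$B$.
\end{definition}

\begin{definition}\label{def:thin}
A set $B\subseteq[1,t]$ is \emph{thin at~$t$} if $B\cup\{t\}$ is connected and $\Gamma(B)\le|B|$. Let $\calT(t,n)$ be the event that some set of size~$n$ is thin at~$t$.
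\end{definition}

\begin{observation}\label{obs:local}
Suppose that $d=d(t)\ge2$ and $1\le n\le d$. Let $V=[t-d\ell_{d+1},t]$ and $V^+=[t-(d+1)\ell_{d+1},t]$. Every set of size~$n$ that is thin at~$t$ is contained in~$V$, and $\calT(t,n)$ is determined by the red balls born in~$V^+$. Moreover, $V^+$ is contained in $(t/2,t]$ and in the union of epochs $d-1$ and~$d$.
\end{observation}
\begin{proof}
The trace of a ball born at $b\le t$ lies in $[b,b+\ell_{d+1}]$. Each element of the thin set is joined to~$t$ by a path in $[1,t]$ with at most $n$ edges. This gives the first two claims. The last holds because epoch $d-1$ has length $2(d+1)\ell_{d+1}$ and ends before~$t$.
\end{proof}

Lemma~\ref{lem:thin} is the main estimate. There are too many connected sets for a direct union bound. Instead, we specify $O(\sqrt n)$ elements of a thin set by following traces. These determine a container of size $O(d)$, which holds enough of the thin set to exhibit a shortage of balls.

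\begin{lemma}\label{lem:thin}
There are constants $0<\eta\le1/4$ and $d_0$ such that, whenever $d=d(t)\ge d_0$ and $1\le n\le4\eta d$,
\[
\pr(\calT(t,n))\le\exp\big(-\rho\sqrt{nd}/8\big).
\]
\end{lemma}
\begin{proof}
Define a random set $A$ by taking $A=S_d$ if $\max S_d\le\ell_d$ and $A=\emptyset$ otherwise. For finite $F\subseteq\Z$, let $w(F)=\E|F-A|$. This function is monotone, and adding one element to~$F$ increases it by at most~$d$. Since $\pr(A\ne\emptyset)\ge1/2$, Lemma~\ref{lem:ruzsa}(i) shows that
\begin{equation}\label{eq:expand}
w(B)\ge z:=\tfrac12\sqrt{nd}\qquad\text{whenever }|B|=n.
\end{equation}
Take $V$ and $V^+$ from Observation~\ref{obs:local}. If $F\subseteq V$ then $F-A\subseteq V^+$. The trace of a red ball with schedule~$S$ born at $b\in V^+$ contains $b+A$. Therefore
\begin{equation}\label{eq:mean}
\E\,\Gamma(F)\ge\rho\,w(F)\qquad\text{for all }F\subseteq V.
\end{equation}

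\noindent\textbf{Containers:}
For finite $F\subseteq\Z$ and $v\in\Z$, define
\[
c_F(v)=\E\bigg[\frac{|(v-A)\cap(F-A)|}{|A|}\bigg]
\qquad\text{and}\qquad
Q(F)=\{v\in\Z:c_F(v)\ge1/4\},
\]
where the fraction is read as~$0$ if $A$ is empty. The set $Q(F)$ is deterministic and is monotone in~$F$. It contains~$F$, because $c_F(v)=\pr(A\ne\emptyset)$ for $v\in F$. Each element of $F-A$ lies in $v-A$ for exactly $|A|$ values of~$v$. So $\sum_vc_F(v)=w(F)$, and
\begin{equation}\label{eq:container}
|Q(F)|\le4w(F).
\end{equation}
If $A$ is non-empty then $|A|\ge\sqrt d$. Hence for $v\notin Q(F)$,
\begin{equation}\label{eq:gain}
w(F\cup\{v\})-w(F)=\E\big|(v-A)\setminus(F-A)\big|\ge\sqrt d\,\big(\pr(A\ne\emptyset)-c_F(v)\big)\ge\sqrt d/4.
\end{equation}

\noindent\textbf{Codes:}
For each finite non-empty set~$R$ of steps, let $Y_R$ be the number of red balls with trace~$R$. These are independent Poisson variables; let $\nu_R=\E Y_R$. By Definition~\ref{def:trace} and~\eqref{eq:sizes}, for every step $v\le t$,
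\begin{equation}\label{eq:degree}
\sum_{R\ni v}\nu_R\le\rho(d+1),\qquad\text{and}\qquad|R|\le d+1\ \text{ whenever $v\in R$ and $\nu_R>0$.}
\end{equation}

Consider a tuple $(\sigma;R_1,f_1,\dots,R_j,f_j)$, where $\sigma\in\{0,1\}^{8d}$ has at most $n$ ones, each $R_i$ is a set with $\nu_{R_i}>0$, and $f_i\in R_i$. Let $F_i=\{f_1,\dots,f_i\}$. List the elements of $Q(F_1)$ in increasing order, then those of $Q(F_2)\setminus Q(F_1)$, and so on. Let $B_i$ consist of the elements of $Q(F_i)$ whose position~$r$ in this list satisfies $r\le8d$ and $\sigma_r=1$. Set $F_0=B_0=\emptyset$. The sets $B_i$ are increasing and have size at most~$n$, and $B_i$ is determined by $\sigma$ and $f_1,\dots,f_i$. We call the tuple a \emph{code} if
\begin{enumerate}[(C1)]
\item $1\le j\le3\sqrt n$,
\item each $R_i$ meets $B_{i-1}\cup\{t\}$, and
\item $B_j\subseteq V$ and $w(B_j)\ge z$.
\end{enumerate}
The set of codes is deterministic. A code \emph{occurs} if $Y_{R_i}\ge1$ for every~$i$ and $\Gamma(B_j)\le n$.

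\medskip\noindent\textbf{A thin set gives a code that occurs:}
Suppose that $B$ is thin at~$t$, that $|B|=n$, and that $\Gamma(\{t\})\ge1$. Starting from $F_0=B_0=\emptyset$, do the following for $i=1,2,\dots$ as long as $w(B_{i-1})<z$. By~\eqref{eq:expand}, $B_{i-1}$ is a proper subset of~$B$. There is a red ball whose trace~$R_i$ meets $B_{i-1}\cup\{t\}$ and contains some $f_i\in B\setminus B_{i-1}$. Indeed, if $t\in B\setminus B_{i-1}$ then we can take $f_i=t$, and otherwise this follows from the connectivity of $B\cup\{t\}$. Put
\[
F_i=F_{i-1}\cup\{f_i\}\qquad\text{and}\qquad B_i=B\cap Q(F_i).
\]
Then $F_i\subseteq B_i$ and $f_i\notin Q(F_{i-1})$. The procedure stops after some number $j\ge1$ of rounds, with $w(B_j)\ge z$. By~\eqref{eq:gain},
\[
(j-1)\sqrt d/4\le w(F_{j-1})\le w(B_{j-1})<z,
\]
so $j\le3\sqrt n$. Also $w(F_j)\le z+d\le2d$, so $|Q(F_j)|\le8d$ by~\eqref{eq:container}. Let $\sigma$ record which of the listed elements of $Q(F_j)$ belong to~$B$, padded with zeros. This gives a code with the same sets~$B_i$. It occurs because $\Gamma(B_j)\le\Gamma(B)\le n$.

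\medskip\noindent\textbf{Summing over codes:}
The \emph{weight} of a code is $\prod_R\nu_R$, where $R$ ranges over the distinct sets among $R_1,\dots,R_j$. With the same range for~$R$, the probability that the code occurs is at most
\[
2^n\,\E\Big[2^{-\Gamma(B_j)}\prod_RY_R\Big]
\le2^ne^{-\E\Gamma(B_j)/2}\prod_R\nu_R
\le2^ne^{-\rho z/2}\prod_R\nu_R.
\]
The first inequality uses independence and~\eqref{eq:poisson}, and the second uses~\eqref{eq:mean} and~(C3).

Fix $\sigma$ and the first $i-1$ pairs of a code. The set $R_i$ either repeats an earlier set, contributing a factor of~$1$ to the weight, or is new, contributing~$\nu_{R_i}$. By~(C2) and~\eqref{eq:degree}, the sum of these factors over all choices of $(R_i,f_i)$ is at most
\[
\big(i-1+\rho(n+1)(d+1)\big)(d+1)\le d^4
\]
for large~$d$. There are at most $(8ed/n)^n$ choices of~$\sigma$. So the total weight of all codes is at most $(8ed/n)^n\cdot3\sqrt n\,d^{12\sqrt n}$.

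It remains to allow for $\Gamma(\{t\})=0$. In this case the only non-empty set that is thin at~$t$ is~$\{t\}$. So this case matters only for $n=1$, when its probability is at most $e^{-\rho z}$ by~\eqref{eq:expand} and~\eqref{eq:mean}. Altogether, for large~$d$,
\[
\pr(\calT(t,n))\le\exp\Big(n\log\frac{16ed}{n}+14\sqrt n\log d-\frac\rho4\sqrt{nd}\Big).
\]
Choose $\eta\le1/4$ so that $\sqrt x\log(16e/x)\le\rho/16$ for all $0<x\le4\eta$. Choose $d_0$ large enough that also $14\log d\le\rho\sqrt d/16$ for $d\ge d_0$. Then each of the two positive terms is at most $\rho\sqrt{nd}/16$.
\end{proof}

\subsection{Alarms}

\begin{definition}\label{def:guard}
Let $m(t)=\lceil\eta\,d(t)\rceil$. The \emph{guarded process} uses only the red balls, each scheduled at the steps in its trace. Just before step~$t$, its \emph{clusters} are the connected components of the set of earlier steps at which a ball escaped. There is an \emph{alarm} at step~$t$ if at most one ball sends at~$t$ and the clusters adjacent to~$t$ have total size at least~$m(t)$. A step is jammed exactly when it has an alarm.
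\end{definition}

The first $t$ steps of the guarded process are determined by the red balls born in $[1,t]$. Let $\calT(t)$ be the union of the events $\calT(t,n)$ with $1\le n\le2m(t)$.

\begin{lemma}\label{lem:witness}
If there is an alarm at step~$t$, then $\calT(t,n)$ occurs for some $n\in[m(t),2m(t)]$. If step~$t$ is open in the guarded process, then $\calT(t)$ occurs.
\end{lemma}
\begin{proof}
An escape at step~$v$ merges $v$ with the clusters adjacent to it. There is no alarm at~$v$, so the new cluster has size at most~$m(v)$. Since $m$ is non-decreasing, every cluster just before step~$t$ has size at most~$m(t)$.

Suppose that the trace of a ball contains a step~$v$ of a cluster. Either the ball escaped at~$v$, or it did not send at~$v$ because it had escaped at an earlier step of its trace. That step is adjacent to~$v$, so in both cases the ball escaped at a step of the same cluster. Different balls escape at different steps. Hence $\Gamma(B)\le|B|$ for every union~$B$ of clusters.

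If there is an alarm at~$t$, collect clusters adjacent to~$t$ one at a time until their union has size at least~$m(t)$. This union has size at most $2m(t)$ and is thin at~$t$.

If $t$ is open, let $B$ be the union of all clusters adjacent to~$t$, so that $|B|<m(t)$. With at most one exception, the balls whose traces contain~$t$ have already escaped, and they did so at steps in~$B$. Thus $\Gamma(B\cup\{t\})\le|B|+1$, and $B\cup\{t\}$ is thin at~$t$.
\end{proof}

\begin{corollary}\label{cor:alarm}
There are constants $\beta,C>0$ such that, for every~$t$, the probability of an alarm at step~$t$ is at most $Ce^{-8\beta d(t)}$. Also, $\pr(\calT(t))\to0$ as $t\to\infty$.
\end{corollary}
\begin{proof}
When $d=d(t)$ is large, $2m(t)\le4\eta d\le d$. By Lemmas~\ref{lem:thin} and~\ref{lem:witness}, the two probabilities are then at most $d\exp(-\rho\sqrt\eta\,d/8)$ and $d\exp(-\rho\sqrt d/8)$, respectively. Take $8\beta=\rho\sqrt\eta/16$, and choose $C$ to cover the finitely many remaining epochs.
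\end{proof}

\subsection{Replacing alarms by collisions}

With $\beta$ as in Corollary~\ref{cor:alarm}, define
\[
\Phi(T)=\sum_{d\ge1}\min\{T,\ell_d\}\,e^{-\beta d}.
\]

\begin{lemma}\label{lem:ignite}
If $\liminf_{T\to\infty}\Phi(T)/\log T=0$, then $q(0)=0$.
\end{lemma}
\begin{proof}
Let $T$ tend to infinity along a sequence on which $\Phi(T)=o(\log T)$. From the lengths of the epochs,
\[
\sum_{t=1}^Te^{-2\beta d(t)}\le\sum_{d\ge1}2(d+2)\min\{T,\ell_{d+2}\}e^{-2\beta d}=O(\Phi(T))=o(\log T).
\]
The terms on the left are non-increasing, so $e^{-2\beta d(t)}\le(\log T)/t$ for all $t\le T$ when $T$ is large. Let $K=\lfloor\sqrt T\rfloor$. Corollary~\ref{cor:alarm} now gives two bounds.
\begin{enumerate}[(i)]
\item The expected number of alarms in $[1,K]$ is $o(\log T)$.
\item The probability of an alarm in $(K,T]$ is at most $C\sum_{t>K}((\log T)/t)^4=o(1/K)$.
\end{enumerate}

For each integer $0\le i<K/2$, let $G_i$ be the copy of the guarded process that uses the red balls born after step~$iK$, with its clock and its epochs shifted by~$iK$. Call a step \emph{blue} if at least two blue balls are born at that step and are scheduled at age~$0$. Blue steps are blocked in the original process. Steps are blue independently of each other and of the red balls, with some fixed probability $\theta>0$.

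Call $i$ \emph{good} if every alarm of~$G_i$ in $(iK,(i+1)K]$ is at a blue step. This event is determined by the balls born in that interval, so these events are independent. If $Z$ is the number of alarms in question, then by Jensen's inequality and~(i),
\[
\pr(i\text{ is good})=\E[\theta^Z]\ge\theta^{\E Z}=T^{-o(1)}.
\]
So with probability $1-o(1)$ there is a good index; let $I$ be the least one. By~(ii) and a union bound, with probability $1-o(1)$ no process~$G_i$ has an alarm in $((i+1)K,T]$. When both events occur, every jammed step of~$G_I$ up to~$T$ is blocked in the original process. If step~$T$ is open in the original process, then by Lemma~\ref{lem:compare} it is open in~$G_I$.

Let $\calE_i$ be the event $\calT(T-iK)$, defined using the balls and the clock of~$G_i$. By Lemma~\ref{lem:witness}, this event occurs if step~$T$ is open in~$G_i$. Since $T-iK\ge T/2$, Observation~\ref{obs:local} shows that $\calE_i$ is determined by balls born after step $iK+T/4\ge(i+1)K$. It is therefore independent of the event $I=i$. Hence
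\[
q_T(0)\le o(1)+\sum_i\pr(I=i)\,\pr(\calE_i)\le o(1)+\sup_{t\ge T/2}\pr(\calT(t)),
\]
which tends to~$0$ by Corollary~\ref{cor:alarm}.
\end{proof}

\section{Main result for acknowledgement-based protocols}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Observation~\ref{obs:standard}, we may assume that the protocol is standard. If $q(0)=0$ then the theorem follows from Lemma~\ref{lem:zero}. Otherwise, by Lemma~\ref{lem:ignite}, there is a $c>0$ such that $\Phi(T)\ge c\log T$ for all large~$T$.

Let $D$ be large enough that $\sum_{d\ge D}e^{-\beta d/2}\le c/2$. We claim that for every sufficiently large~$T$,
\begin{equation}\label{eq:scale}
\min\{T,\ell_d\}\ge e^{\beta d/2}\log T\qquad\text{for some }d\ge D.
\end{equation}
Indeed, if this fails then $\Phi(T)\le\sum_{d<D}\ell_d+(c/2)\log T$, which is less than $c\log T$ for large~$T$.

Apply Lemma~\ref{lem:survive} with $\eps=\beta/4$ and with $d$ from~\eqref{eq:scale}, taking $D$ large enough that $D\ge d_1$ and $e^{\beta D/4}\ge2$. Then $u\ge e^{\beta D/4}\log T$, so for all large~$T$,
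\[
\pr\big(N(T)\le e^{\beta D/4}\log T\big)\le2T^{-2}.
\]
By the Borel--Cantelli lemma, $\liminf_TN(T)/\log T\ge e^{\beta D/4}$ almost surely. Since $D$ is arbitrarily large, $N(T)/\log T\to\infty$ almost surely.

By~\eqref{eq:scale}, there are also infinitely many~$d$ with $\ell_d\ge e^{\beta d/2}$. Fix $0<\eps\le\beta/4$, and for each large such~$d$ apply Lemma~\ref{lem:survive} with $T=\ell_d$. Now
\[
u=\ell_de^{-\eps d}\ge\ell_d^{\,1-2\eps/\beta}\ge e^{\beta d/4},
\]
so the failure probabilities are summable over~$d$. Thus, almost surely, $N(T)\ge T^{1-2\eps/\beta}$ for infinitely many~$T$. Since $\eps$ is arbitrarily small and $N(T)=O(T)$ almost surely, $\limsup_T\log N(T)/\log T=1$.
\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:main} settles stability and transience for all acknowledgement-based protocols, and Theorem~\ref{thm:backoff} gives the asymptotic backlog for all backoff protocols. We have not proved their natural common strengthening, which is that \emph{every} acknowledgement-based protocol has throughput zero. We conjecture that this holds for all standard protocols. Some restriction is needed, since a protocol that sends once and then waits forever has positive throughput.

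Two cases of this conjecture follow from our results. Lemma~\ref{lem:ignite} covers every standard protocol with $\ell_d=e^{o(d)}$, because $\Phi$ is then bounded. Theorem~\ref{thm:diffuse} covers every diffuse protocol. This includes windowed backoff, where the waiting times are independent and the $k$'th is uniform on $[1,w_k]$ for an arbitrary sequence of positive integers~$w_k$. (Argue as in Observation~\ref{obs:diffuse}, taking $W$ to be a record value of~$w_k$ if these are unbounded.) One remaining case consists of protocols whose waiting times grow very quickly and are nearly deterministic. For these, a small number of escapes can remove all of the long-range noise from a structured set of steps, so the proof of Lemma~\ref{lem:withdraw} does not apply.

It would also be interesting to know how quickly the throughput of a given backoff protocol decays. Each application of Lemma~\ref{lem:withdraw} passes to a time scale that is at least exponentially longer, so our proof gives only very weak information about the meta-stability question raised in~\cite{GL}.

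\end{document}
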